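# The growth of multiple zeta values at roots of unity of large order

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Deligne–Goncharov bound for the dimension of the space of multiple zeta values of weight $n$ at the $N$-th roots of unity grows at least like $(\varphi(N)/2)^n$. We show that for a large prime $N$ the motivic dimension has exponential growth rate asymptotic to $\gamma N$, where $\gamma$ is a constant with $0.3936<\gamma<0.3945$. The corresponding upper bound holds for the numbers themselves, for every large $N$, uniformly in the weight.

**Table of contents**

0. Introduction
1. The Lie algebra generated in degree one
2. Subgroups of index two
3. Subgroups of index four
4. The constant $\gamma$
5. A lower bound uniform in the degree
6. Multiple zeta values at the $N$-th roots of unity

Appendix. Reminders on enveloping algebras and on ranks

Bibliography

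## 0. Introduction

Let $N\ge3$ have $\nu$ prime factors. Let $D_n(N)$ be the dimension of the $\mathbb Q$-vector space spanned by the multiple zeta values of weight $n$ at the $N$-th roots of unity, and let $d_n(N)$ be its motivic counterpart (1.4). Deligne and Goncharov (2005), 5.24 and 5.25, prove that $D_n(N)\le d_n(N)\le b_n(N)$, where
$$\sum b_n(N)t^n=\frac1{1-(\varphi(N)/2+\nu)t+(\nu-1)t^2}.$$
One has $b_n(N)\ge(\varphi(N)/2)^n$. The period conjecture predicts that $D_n=d_n$. The inequality $d_n\le b_n$ comes from replacing the image of the motivic Lie algebra, acting on the fundamental group of $\mathbb G_m-\mu_N$, by a free Lie algebra.

Nothing is lost in this replacement when $N$ is a power of $2$ or of $3$: see Deligne (2010), Hirose (2024), and Brown (2012) for $N=1$. For a prime $p\ge5$, Goncharov (2001) showed that the image is not free. He related its part of depth equal to the weight to the cohomology of congruence subgroups, in weights $2$ and $3$, and later (2019) in weight $4$. Zhao (2008) deduced that $D_2(p)\le(5p+7)(p+1)/24$. To our knowledge, the rate of growth of $d_n(p)$ with the weight had not been located.

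We prove that this rate is asymptotic to $\gamma p$, for a constant $\gamma$ with
$$0.3936<\gamma<0.3945 .$$
In particular, there is a constant $C$ such that, for every large prime $p$ and **every** weight $n$,
$$(0.3936\,p)^n\le d_n(p)\le C\,(0.3945\,p)^n .$$
The upper bound holds for all large $N$. It improves on $b_n(N)$ by an exponential factor as soon as $\varphi(N)\ge0.79N$, for instance for all large powers of primes $\ge5$. The lower bound holds when $\varphi(N)/N$ is close to $1$, and shows that $\gamma$ is the best constant for the motivic dimension. In each fixed weight, $d_n(p)/p^n$ has a limit $c_n$, and we compute it for $n\le5$. For $n\le4$ its value is implicit in Goncharov's results. The precise statements are 6.1 and 6.2.

We expect that $\sum c_nt^n=1/(1-t/2+t^2/24)$, which would give $\gamma=(3+\sqrt3)/12=0.39433\ldots$. We do not prove this.

For large $N$ only the generators of degree one matter. The Lie algebra that they generate makes sense with $\mu_N$ replaced by any finite abelian group. By Lück's approximation theorem, its dimensions depend to first order only on the order of the group (§1). This lets us study a prime level by means of groups of even order. A subgroup of index two gives rise to a free ideal (§2). The two groups of order four then give two opposite inequalities between the series $c(t)=\sum c_nt^n$, $c(2t)$ and $c(4t)$ (§3), and these nearly determine $c$ (§4). In §5 we pass from a fixed degree to all degrees. In §2 and §5 we restrict to words on which the derivations become simple. This idea comes from Deligne (2010) and Hirose (2024), who use it modulo $2$ or $3$.

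## 1. The Lie algebra generated in degree one

**1.1.** Let $G$ be a finite abelian group, written additively. For $S\subset G$, let $E_S$ be the $\mathbb Q$-vector space with basis $(e_x)_{x\in S}$, placed in degree one. Let $L_S\subset T_S$ be the free Lie algebra and the tensor algebra on $E_S$. We omit the index when $S=G$. A word $e_{x_1}\cdots e_{x_n}$ is also written $(x_1,\dots,x_n)$. For $w\in T$, we write $w|_S$ for the result of setting $e_x=0$ for $x\notin S$.

Let $\tau_y$ and $\varepsilon$ be the automorphisms $e_x\mapsto e_{x+y}$ and $e_x\mapsto e_{-x}$ of $T$. If $S=-S$, let $E_S^+$ be the part of $E_S$ fixed by $\varepsilon$. Put $V=V(G):=E^+$.

A family $u=(u_x)_{x\in G}$ of elements of $L$ defines the derivation $\partial_u:e_x\mapsto[e_x,u_x]$. These families form a Lie algebra $\mathfrak t(G)$ for the bracket
$$\{u,u'\}_x=[u_x,u'_x]+\partial_uu'_x-\partial_{u'}u_x .$$
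It acts on $T$ by each of the formulas
$$u\cdot w=\partial_uw+u_0w,\qquad u\star_vw=\partial_uw+u_0w-wu_v\quad(v\in G).$$
We identify $a\in L$ with the family $(\tau_xa)$. This makes $L$ a subalgebra of $\mathfrak t(G)$, with
$$\{a,b\}=[a,b]+\partial_ab-\partial_ba .$$

Let $\mathfrak g(G)$ be the subalgebra of $(L,\{\ ,\ \})$ generated by $V$, and let $A=A(G)$ be its enveloping algebra. By A.2, the map $a\mapsto a\cdot1$ from $A$ to $T$ is injective. In particular $\dim A_n\le|G|^n$.

**1.2.** Inequalities between power series are meant term by term. Let $X$ be a graded vector space depending on an integer $N$ that tends to infinity. We put
$$[X]:=\sum_n\ \lim_N\frac{\dim X_n}{N^n}\ t^n$$
when the limits exist. We call $X$ *negligible* if $[X]=0$.

**Proposition 1.3.** *There is a series $c(t)=\sum c_nt^n=1+t/2+\cdots$ such that, for every finite abelian group $H$,*
$$[A(\mathbb Z/N\times H)]=c(|H|\,t).$$
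*One has $c_{i+j}\le c_ic_j$. The numbers $96c_3$, $23040c_4$ and $46080c_5$ are integers.*

*Proof.* The element $e_y+e_{-y}$ sends the word $(x_1,\dots,x_j)$ to
$$\sum_\pm\Big((\pm y,x_1,\dots,x_j)+\sum_i\big((\dots,x_i,x_i\pm y,\dots)-(\dots,x_i\pm y,x_i,\dots)\big)\Big).$$
Each term is obtained from $(y,x_1,\dots,x_j)$ by a substitution in $\mathrm{GL}_{j+1}(\mathbb Z)$. Hence $A_n\cdot1$ is the image of an element $S_n\in\mathbb Z[\mathrm{GL}_n(\mathbb Z)]$, independent of $G$, acting on the permutation module $T_n=\mathbb Q[G^n]$.

For $G=\mathbb Z/N\times H$, a given matrix other than $1$ fixes a proportion $O(1/N)$ of $G^n$. By A.3, the first assertion holds with $c_n$ the von Neumann rank of $S_n$. The second follows from $A_{i+j}=A_iA_j$.

By A.3 again, $2|\mathrm{SL}_n(\mathbb F_p)|\,c_n$ is an integer for every odd prime $p$. For $n=3,4,5$, the greatest common divisor of the numbers $2|\mathrm{SL}_n(\mathbb F_p)|$, $p=3,5,7$, is respectively $96$, $23040$ and $46080$. ∎

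We define
$$\gamma:=\lim c_n^{1/n}=\inf_{n\ge1} c_n^{1/n}.$$

**1.4.** Let $N\ge3$, and identify $\mu_N$ with $G=\mathbb Z/N$. In Deligne and Goncharov (2005), §5, the graded motivic Lie algebra maps to the free Lie algebra on the $e_x$ and on one more letter, attached to the puncture $0$, endowed with the Ihara bracket. The Lie algebra $(L,\{\ ,\ \})$ of 1.1 is the subalgebra in which the extra letter does not occur. Let $\mathcal I$ be the image of the motivic Lie algebra. The motivic dimension $d_n(N)$ is defined by
$$\sum d_n(N)t^n=\frac1{1-t}\sum\dim(U\mathcal I)_n\,t^n .$$
We use three results of that paper.

(a) $D_n(N)\le d_n(N)$ (Theorem 5.24).

(b) $\mathcal I$ is generated by its part $Y$ of degree one, together with at most $\varphi(N)/2$ elements in each degree $\ge2$ (2.3, and the proof of 5.25).

(c) $Y$ is contained in $V$. It is the space of even punctured distributions, of dimension $\varphi(N)/2+\nu-1$ (Theorem 6.8).

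For any subspace $Y$ of $V$, let $A^Y$ be the subalgebra of $A$ that it generates, and let $a^Y(t)$ be the Hilbert series of $A^Y$.

**Lemma 1.5.** *With $Y$ as in 1.4 (b),*
$$a^Y(t)\le\sum\dim(U\mathcal I)_n\,t^n\le\frac{a^Y(t)}{1-a^Y(t)\,Nt^2/(1-t)} .$$
*If $N\to\infty$ with $\varphi(N)/N\to1$, then $[A^Y]=[U\mathcal I]=c$, and $d_n(N)/N^n\to c_n$ for each $n$.*

*Proof.* The algebra $A^Y$ is the enveloping algebra of the Lie algebra generated by $Y$, so it embeds in $U\mathcal I$. By (b), $U\mathcal I$ is spanned by alternating products of elements of $A^Y$ and of generators of degree $\ge2$. This gives the inequalities. They imply that, for fixed $n$, both $\dim(U\mathcal I)_n$ and $d_n(N)$ equal $\dim A_n^Y+O(N^{n-1})$.

Finally, $Y^{\otimes n}$ has codimension at most $nN^{n-1}\dim(V/Y)$ in $V^{\otimes n}$, and $\dim(V/Y)=o(N)$ by (c). ∎

## 2. Subgroups of index two

**2.1.** Let $G$ be a subgroup of index two of a finite abelian group $\widetilde G$, and put $O:=\widetilde G-G$. The Lie algebra $\mathfrak g(G)$ is a subalgebra of $\mathfrak g(\widetilde G)$. It acts on $L_O$ by the derivations $\partial_g$. Let
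$$\mathfrak k(\widetilde G,G)\subset L_O$$
be the smallest Lie subalgebra, for the ordinary bracket, that contains $E_O^+$ and is stable under $\mathfrak g(G)$. It is free, being a subalgebra of a free Lie algebra. Its elements are fixed by $\varepsilon$, because $\partial_g$ commutes with $\varepsilon$ for $g\in V(G)$.

**Theorem 2.2.** *The map $\ell\mapsto(\ell|_O,\ell|_G)$ is an isomorphism of Lie algebras*
$$\mathfrak g(\widetilde G)\xrightarrow{\ \sim\ }\mathfrak k(\widetilde G,G)\rtimes\mathfrak g(G).$$

*Proof.* For $x\ne y$ in $\widetilde G$, let $t_{x,y}\in\mathfrak t(\widetilde G)$ be the family with component $e_y$ at $x$, component $e_x$ at $y$, and $0$ elsewhere. These elements satisfy the infinitesimal braid relations: for distinct indices,
$$\{t_{x,y},t_{x',y'}\}=0,\qquad\{t_{x,y},\,t_{x,z}+t_{y,z}\}=0 .$$
The family $(e_x)_x$ is central. For $z\in O$, put $s_z:=\sum_{x\in G}t_{x,x+z}$.

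An element $f=\sum f(z)e_z$ of $E_O^+$, viewed as a family, is $\sum f(z)s_z$. An element $g=\sum g(y)e_y$ of $V(G)$ is, up to a central term, the sum of the $g(x'-x)\,t_{x,x'}$ over the unordered pairs contained in $G$ or in $O$. Therefore
$$\begin{aligned}
\{g,s_z\}&=\sum_{x\in G}\sum_{y\ne0}g(y)\,\{t_{x,x-y}+t_{x+z,x+z+y},\ t_{x,x+z}\}\\
&=\sum_{x\in G}\sum_{y\ne0}g(y)\,\{t_{x,x+z},\ t_{x-y,x+z}+t_{x,x+z+y}\}
=\sum_yg(y)\{s_z,s_{z+y}\}.
\end{aligned}$$
On the other hand, $\partial_ge_z=\sum_yg(y)[e_z,e_{z+y}]$. Since $V(G)$ generates $\mathfrak g(G)$, the map $e_z\mapsto s_z$ and the inclusion of $\mathfrak g(G)$ define a homomorphism
$$s:L_O\rtimes\mathfrak g(G)\longrightarrow\mathfrak t(\widetilde G).$$

On the quotient $T_O$ of $T$, the operator $w\mapsto s_z\cdot w$ is left multiplication by $e_z$. On the quotient $T_G$ it is zero. Hence the component at $0$ of $s(\kappa,g)$, which is $s(\kappa,g)\cdot1$, restricts to $\kappa$ on $O$ and to $g$ on $G$. In particular $s$ is injective.

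The subalgebra of $L_O\rtimes\mathfrak g(G)$ generated by $E_O^+$ and $V(G)$ is $\mathfrak k(\widetilde G,G)\rtimes\mathfrak g(G)$. Its image under $s$ is generated by $V(\widetilde G)$, so it is $\mathfrak g(\widetilde G)$. ∎

**2.3.** Put
$$k(t):=\frac{c(2t)}{c(t)},\qquad m(t):=1-\frac1{k(t)}.$$
Take $G=\mathbb Z/N\times H$ and $\widetilde G=\mathbb Z/N\times\widetilde H$, with $H$ of index two in $\widetilde H$. By 1.3, 2.2 and A.1, the free Lie algebra $\mathfrak k=\mathfrak k(\widetilde G,G)$ satisfies
$$[U\mathfrak k]=k(|H|t),\qquad[\mathfrak k^{\rm ab}]=m(|H|t).$$
In particular $m\ge0$. Since $U\mathfrak k\subset T_O$, we also have $k(t)\le1/(1-t)$.

## 3. Subgroups of index four

In this section $G=\mathbb Z/N$, and $N$ tends to infinity through the odd primes. The cyclic group of order four gives an upper bound.

**Proposition 3.1.** *One has $m(2t)=(t-r(t))\,k(t)$, with $r(t)\ge0$.*

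*Proof.* Let $\widetilde G=G\times\mathbb Z/4$ and $G'=G\times\{0,2\}$. Put
$$\widetilde{\mathfrak k}=\mathfrak k(\widetilde G,G'),\qquad\mathfrak k=\mathfrak k(G',G),\qquad M=\widetilde{\mathfrak k}^{\rm ab}.$$
Write $e'_x=e_{(x,1)}$ and $e''_x=e_{(-x,3)}$. The elements $\eta_x=e'_x+e''_x$ form a basis of the part $M_1$ of degree one. This part generates $M$ as a module over $\mathfrak g(G')=\mathfrak k\rtimes\mathfrak g(G)$. We show that, up to a negligible error, it already generates $M$ over $\mathfrak k$.

Put $\beta(x,x')=[e'_x,e''_{x'}]+[e''_x,e'_{x'}]$, so that $\beta(x',x)=-\beta(x,x')$. For $g=e_{(y,0)}+e_{(-y,0)}$ and $f=e_{(y,2)}+e_{(-y,2)}$, one finds
$$\partial_g\eta_x=\sum_\pm\big([\eta_x,\eta_{x\pm y}]-\beta(x,x\pm y)\big),\tag{3.1.1}$$
$$\partial_f\eta_x=\beta(x,-x+y)+\beta(x,-x-y).\tag{3.1.2}$$
Let $B$ be the span of the $\beta(x,x')$, and let $B'$ be the span of the elements (3.1.2).

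A linear form on $B/B'$ is given by an antisymmetric function $\psi$ such that $\psi(x,x')=\psi(-2x-x',x)$. Applying this twice gives
$$\psi(x,x')=\psi(x+2s,\,x'-2s),\qquad s=x+x'.$$
Thus $\psi$ is constant on each line $x+x'=s$ with $s\ne0$, and $\dim B/B'\le2N$. Choose a complement $B_0$ of $B'$ in $B\cap\widetilde{\mathfrak k}$. It lies in degree two and has dimension at most $2N$, so the submodule $M^0$ of $M$ that it generates is negligible.

By (3.1.1), we have $V(G)M_1\subset\mathfrak k_1M_1$ in $M/M^0$. Since $\mathfrak g(G)$ normalizes $\mathfrak k$, the subspace $U\mathfrak k\cdot M_1$ of $M/M^0$ is stable under $\mathfrak g(G')$. It is therefore all of $M/M^0$. Hence $[H_0(\mathfrak k,M)]=t$.

As $\mathfrak k$ is free, A.1 (b) gives an exact sequence
$$0\to U\mathfrak k\otimes H_1(\mathfrak k,M)\to U\mathfrak k\otimes H_0(\mathfrak k,M)\to M\to0 .$$
By 2.3, $[M]=m(2t)$ and $[U\mathfrak k]=k(t)$. The proposition follows, with $r=[H_1(\mathfrak k,M)]$. ∎

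The other group of order four gives a lower bound.

**Proposition 3.2.** *One has*
$$k(2t)\ge\frac{1-m(t)}{1-3m(t)+m(t)^2}.$$

*Proof.* Let $\widetilde G=G\times(\mathbb Z/2)^2$. Let $G_1,G_2,G_3$ be the nontrivial cosets of $G$, each identified with $G$ by the first projection. Write $E_i$, $L_i$, $T_i$ for $E_{G_i}$, $L_{G_i}$, $T_{G_i}$. The Lie algebras $\mathfrak k^{(i)}=\mathfrak k(G\cup G_i,G)\subset L_i$ are three copies of one Lie algebra $\mathfrak k$. Put $G'=G\cup G_1$ and
$$\widetilde{\mathfrak k}=\mathfrak k(\widetilde G,G')\subset\mathrm{Lie}(E_2\oplus E_3).$$
This Lie algebra contains $\mathfrak k^{(2)}$ and $\mathfrak k^{(3)}$, and $[U\widetilde{\mathfrak k}]=k(2t)$.

*Initial terms.* Grade $\mathrm{Lie}(E_2\oplus E_3)$ by the degree in $E_3$. Let $\mathrm{gr}\,\widetilde{\mathfrak k}$ be the span of the lowest terms, for this grading, of the elements of $\widetilde{\mathfrak k}$. It is a Lie algebra with the same Hilbert series as $\widetilde{\mathfrak k}$, and it contains $\mathfrak k^{(2)}$ and $\mathfrak k^{(3)}$.

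By 2.2, an element $\kappa\in\mathfrak k^{(1)}$ corresponds to an $\ell\in\mathfrak g(G')$ with $\ell|_{G_1}=\kappa$ and $\ell|_G=0$. The derivation $\partial_\ell$ does not lower the degree in $E_3$. Its component that preserves this degree is
$$\partial^0_\kappa:\quad e_x\mapsto0\ \ (x\in G_2),\qquad e_z\mapsto[e_z,\tau_z\kappa]\ \ (z\in G_3),$$
where $\tau_z\kappa\in L_2$. Hence $\mathrm{gr}\,\widetilde{\mathfrak k}$ is stable under
$$\mathfrak h:=\mathfrak k^{(2)}\times\mathfrak k^{(1)},$$
the first factor acting by inner derivations and the second by $\partial^0$.

*The action of $\mathfrak h$.* The ideal generated by $E_3$ is the free Lie algebra on $T_2\otimes E_3$, where $w\otimes e_z$ stands for $\mathrm{ad}(w)e_z$. The action of $\mathfrak h$ preserves this space of generators:
$$(\kappa',\kappa)(w\otimes e_z)=(\kappa'w-w\,\tau_z\kappa)\otimes e_z .$$
We claim that the resulting map
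$$U\mathfrak h\otimes E_3\longrightarrow T_2\otimes E_3\tag{3.2.1}$$
has a negligible kernel.

It is a direct sum, over $z\in G$, of maps $U\mathfrak h\to T_2$ of the kind considered in A.2. The map $\alpha$ of A.2 has kernel isomorphic to $\mathfrak k\cap\tau_z\mathfrak k$. An element of this intersection is fixed by $\varepsilon$ and by $\tau_z\varepsilon\tau_{-z}$, hence by $\tau_{2z}$. For $z\ne0$ it is thus fixed by all translations, and the intersection has dimension at most $N^{j-1}$ in degree $j$. By A.2, the kernel of $U\mathfrak h\to T_2$ then has dimension $O(N^{n-1})$ in degree $n$, uniformly in $z\ne0$. For $z=0$ it has dimension $O(N^n)$. So the kernel of (3.2.1) has dimension $O(N^n)$ in degree $n+1$, as claimed.

*A free product.* Let $\mathfrak p$ be the smallest $\mathfrak h$-stable subalgebra of $\mathrm{Lie}(U\mathfrak h\otimes E_3)$ that contains $\mathfrak k^{(3)}$. By A.1 (c),
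$$\mathrm{Lie}(U\mathfrak h\otimes E_3)\rtimes\mathfrak h=L_3*\mathfrak h,\qquad\mathfrak p\rtimes\mathfrak h=\mathfrak k^{(3)}*\mathfrak h .$$
Since $[U\mathfrak h]=k^2$, we get
$$[U\mathfrak p]\cdot k^2=\frac1{k^{-1}+k^{-2}-1}=\frac1{1-3m+m^2}.$$
The map (3.2.1) induces a map from $\mathfrak p$ to $\mathrm{gr}\,\widetilde{\mathfrak k}$ with negligible kernel. Its image lies in the ideal generated by $E_3$, so it meets $\mathfrak k^{(2)}$ trivially. By A.1 (a), $k(2t)\ge[U\mathfrak p]\cdot k(t)$. This is the assertion. ∎

## 4. The constant $\gamma$

**Theorem 4.1.** *The series $c(t)$ agrees up to degree $5$ with $c^\circ(t):=1/(1-t/2+t^2/24)$:*
$$c(t)=1+\frac12t+\frac5{24}t^2+\frac1{12}t^3+\frac{19}{576}t^4+\frac5{384}t^5+\cdots .$$

*Proof.* Let $q(t)\ge0$ be the difference of the two sides in 3.2. The series $m$, $r$ and $q$ are explicit expressions in $c$. Let $m^\circ$, $r^\circ$ and $q^\circ$ be the same expressions in $c^\circ$. Then
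$$m^\circ=\Big(\frac t2-\frac{t^2}8\Big)c^\circ=\frac t2+\frac{t^2}8+\frac{t^3}{24}+\frac{t^4}{64}+\frac{7t^5}{1152}+\cdots,\tag{4.1.1}$$
$$r^\circ=\frac{t^3}{24}\,c^\circ=\frac{t^3}{24}+\frac{t^4}{48}+\frac{5t^5}{576}+\cdots.\tag{4.1.2}$$
From the identities
$$\frac{c^\circ(t)}{c^\circ(4t)}=1-3m^\circ+\frac{t^2c^\circ}4,\qquad(m^\circ)^2-\frac{t^2c^\circ}4=\frac{t^4(c^\circ)^2}{192},$$
one gets
$$q^\circ=\frac{t^4}{192}+\frac{7t^5}{384}+\cdots .$$

Let $n\ge2$. Suppose that $c$ and $c^\circ$ agree in degrees $<n$, and put $\delta=c_n-c_n^\circ$. Then $m_n=m_n^\circ+(2^n-1)\delta$, and
$$r_n=r^\circ_n-2^n(2^n-1)\delta,\qquad q_n=q_n^\circ+(2^n-2)(2^n-1)\delta .$$
The inequalities $r_n\ge0$ and $q_n\ge0$, together with 1.3, give the following constraints.

| $n$ | interval containing $\delta$ | $\delta$ is a multiple of |
|---|---|---|
| 2 | $\{0\}$ | |
| 3 | $[0,\ 1/1344]$ | $1/96$ |
| 4 | $[-1/40320,\ 1/11520]$ | $1/23040$ |
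| 5 | $[-7/357120,\ 5/571392]$ | $1/46080$ |

They force $\delta=0$ for $n=2,3,5$.

For $n=4$ we use a theorem of Goncharov. Let $N=p$ be prime. Let $\mathfrak c=\mathcal I\cap L$ be the part of $\mathcal I$ of depth equal to the weight, and let $\widehat{\mathfrak c}$ be its direct sum with a central line of degree one. Let $\Gamma_1(4;p)\subset\mathrm{GL}_4(\mathbb Z)$ be the stabilizer of a nonzero vector modulo $p$. Goncharov (2019), Theorem 1.3, states that for $1\le i\le4$ the part of degree $4$ of $H^i(\widehat{\mathfrak c})$ is $H^{i+2}(\Gamma_1(4;p),\det)$, or a quotient of it when $i=1$.

By A.4 these groups have dimension $o(p^4)$. The Euler characteristic of the part of degree $4$ of $H^*(\widehat{\mathfrak c})$ is the coefficient of $t^4$ in the inverse of the Hilbert series of $U\widehat{\mathfrak c}$. Since $A^Y\subset U\mathfrak c\subset U\mathcal I$, Lemma 1.5 gives $[U\widehat{\mathfrak c}]=c$. So the coefficient of $t^4$ in $1/c$ vanishes, which means that $\delta=0$. ∎

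**Theorem 4.2.** *One has $0.3936<\gamma<0.3945$.*

*Proof.* We now evaluate series with nonnegative coefficients at real $t>0$. Let $m_{\le5}$ and $r_{\le5}$ be the polynomials displayed in (4.1.1) and (4.1.2). By 4.1, they are the truncations of $m$ and $r$.

*Upper bound.* One has $c(2t)=\prod_{j\ge0}k(t/2^j)$ and $m(t/2^j)\le m(t)/2^j$. Hence $c(2t)$ is finite as soon as $m(t)<1$, and then $\gamma\le1/(2t)$.

By 3.1 and 2.3, $m(2t)\le t/(1-t)$ term by term, that is, $m_n\le2^{-n}$. So
$$m(t)\le m_{\le5}(t)+\frac{(t/2)^6}{1-t/2}\qquad(t<2).$$
This gives $m(0.316875)<0.172511$. By 3.1 again,
$$m(2t)\le\frac{t-r_{\le5}(t)}{1-m(t)}\qquad\text{if }m(t)<1 .$$
Applying this twice, we get
$$m(0.63375)<\frac{0.3153116}{0.827489}<0.381047,\qquad m(1.2675)<\frac{0.618897}{0.618953}<1 .$$
Hence $\gamma\le1/2.535<0.3945$.

*Lower bound.* Put $t_0=0.31758$, and suppose that $c(8t_0)$ is finite. Since $k(t)\le c(2t)$, the value $k(2t)$ is then finite for $t\le2t_0$.

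The series $(1-x)/(1-3x+x^2)$ has positive coefficients, and its radius of convergence is $(3-\sqrt5)/2<0.381967$. By 3.2, for $t\le2t_0$ we therefore have
$$m(t)<0.381967\qquad\text{and}\qquad m(2t)\ge m(t)+\frac{m(t)}{1-m(t)}.$$
But $m(t_0)\ge m_{\le5}(t_0)>0.17291$. The second inequality gives $m(2t_0)>0.381968$, which contradicts the first. Hence $\gamma\ge1/(8t_0)>0.3936$. ∎

## 5. A lower bound uniform in the degree

So far the degree was fixed while $N$ tended to infinity. Upper bounds pass to all degrees by submultiplicativity. For lower bounds we construct a large free subalgebra.

**Proposition 5.1.** *Let $0<\gamma'<\gamma$. There is a $\delta>0$ with the following property. For $N$ large, and for every subspace $Y$ of $V(\mathbb Z/N)$ of codimension at most $\delta N$,*
$$\dim A^Y_j\ge(\gamma'N)^j\qquad\text{for all }j .$$

The proof occupies 5.2 to 5.5. Let $G=\mathbb Z/N$. Since $c_n\ge\gamma^n$, we can fix $n\ge1$ such that
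$$\frac{\theta c_n}{20}\ge\gamma'^{\,n+1},\qquad\text{where }\theta:=\frac1{400(n+2)^2}.$$
Order the words of each length lexicographically. The *leading word* of a nonzero homogeneous element of $T$ is the largest word that occurs in it.

**5.2. A supply of words.** Let $P\subset G$ be the set of classes of the integers $v$ with $0<v<N/2$. For $v\in P$, apply A.2 to the action $\star_v$ of $\mathfrak g(G)$. The kernel of $\alpha$ consists of elements fixed by $\tau_v$, so it has dimension at most $N^i/\mathrm{ord}(v)$ in degree $i$. Therefore
$$\dim(A_n\star_v1)\ge\dim A_n-\frac{nN^n}{\mathrm{ord}(v)}.$$
The sum of the $1/\mathrm{ord}(v)$ is at most the number of divisors of $N$, which is $o(N)$.

Let $\Lambda$ be the set of words $we_v$, where $v\in P$ and $w$ is the leading word of an element of $A_n\star_v1$. Then $|\Lambda|\ge(c_n/2+o(1))N^{n+1}$. So, for $N$ large,
$$|\Lambda|\ge\tfrac25\,c_nN^{n+1}.$$

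**5.3. Choice of markers.** For a subset $I$ of $P$, put $I^\pm=I\cup-I$. Let $\Omega$ be the set of words $(x_1,\dots,x_n,v)$ with $v\in I$ such that, in the sequence $(0,x_1,\dots,x_n,v)$, the first and last entries are the only two whose difference lies in $I^\pm$. Call two words *linked* if a letter of the one and a letter of the other differ by an element of $I^\pm$.

Let $X=|\Lambda\cap\Omega|$, and let $X'$ be the number of ordered pairs of linked words of $\Lambda\cap\Omega$. We claim that, for $N$ large, $I$ can be chosen so that
$$X\ge\theta|\Lambda|/3,\qquad X'\le X^2/32.\tag{5.3.1}$$

Put each $v\in P$ in $I$ with probability $\theta$, independently. A given $x\in G$ lies in $I^\pm$ with probability at most $\theta$. This event is independent of the choices made at the $v\ne\pm x$.

For all but $O(N^n)$ words $(x_1,\dots,x_n,v)$, none of the other differences equals $\pm v$. Such a word lies in $\Omega$ with probability at least $\theta(1-(n+2)^2\theta)$. So the expectation of $X$ is at least $\theta|\Lambda|/2$.

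For all but $O(N^{2n+1})$ pairs of words, the last letters $v$ and $v'$ are distinct, and no difference between a letter of the one and a letter of the other equals $\pm v$ or $\pm v'$. Such a pair is linked and lies in $\Omega^2$ with probability at most $(n+1)^2\theta^3\le\theta^2/400$. So the expectation of $X'$ is at most $\theta^2|\Lambda|^2/300$.

The expectation of $X^2-32X'$ is thus at least $\theta^2|\Lambda|^2/9$. Any $I$ that achieves this value satisfies (5.3.1). We fix such an $I$.

**5.4. Elements that act by multiplication.** Let $J\subset T$ be the two-sided ideal spanned by the words in which two letters, at most $n+1$ places apart, differ by an element of $I^\pm$. Let $\mathfrak j\subset L$ consist of the elements all of whose words $(x_1,\dots,x_i)$ have the following property: two entries of $(0,x_1,\dots,x_i)$ differ by an element of $I^\pm$. The formulas of 1.1 show that $\{V,\mathfrak j\}\subset\mathfrak j$, and that
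$$\partial_bT\subset J\qquad\text{if }b\in\mathfrak j\text{ has degree at most }n+1 .\tag{5.4.1}$$

For $v\in I$, the element $g_v=e_v+e_{-v}$ lies in $\mathfrak j$. For $f_1,\dots,f_n\in V$, put
$$a=f_1\cdots f_n\in A_n,\qquad b=\{f_1,\{\dots,\{f_n,g_v\}\dots\}\}\in\mathfrak j .$$
One has $\{f,b'\}=f\star_0b'-\partial_{b'}f$, and $f\star_0$ maps $J_i$ to $J_{i+1}$ for $i\le n$. With (5.4.1), it follows that $b\equiv a\star_0g_v$ modulo $J$. Next,
$$f\star_0(we_vw')=(f\star_vw)\,e_vw'+we_v\,(\partial_fw'+\tau_vf\cdot w'-w'f).$$
So $a\star_0g_v$ is the sum of $(a\star_v1)e_v$, of $(a\star_{-v}1)e_{-v}$, and of words with a letter $\pm v$ before the last place.

Let $\pi$ be the projection of $T_{n+1}$ that deletes the words not in $\Omega$. It kills $J_{n+1}$, and we obtain
$$\pi(b)=\pi\big((a\star_v1)e_v\big).$$
Consequently, each word of $\Lambda\cap\Omega$ is the leading word of $\pi(b)$ for some $b\in\mathfrak j$ that is the iterated bracket of a tensor in $V^{\otimes(n+1)}$. Choose one such tensor for each word. These tensors span a space of dimension $X$. Every nonzero element of this space gives a nonzero $\pi(b)$, with leading word in $\Lambda\cap\Omega$.

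The intersection of this space with $Y^{\otimes(n+1)}$ has codimension at most $(n+1)\delta N^{n+1}$ in it. By 5.2 and (5.3.1), this is at most $X/4$ if $\delta$ is small enough in terms of $n$. We thus find a set $\Lambda'\subset\Lambda\cap\Omega$ with $|\Lambda'|\ge3X/4$, and for each $w\in\Lambda'$ an element $b_w$ of degree $n+1$, such that:

- $b_w$ lies in $\mathfrak j$ and in the Lie algebra generated by $Y$;
- $\pi(b_w)$ has leading word $w$.

**5.5. End of the proof of 5.1.** By (5.4.1),
$$b_{w_1}\cdot(b_{w_2}\cdot(\cdots(b_{w_j}\cdot1)))\equiv b_{w_1}b_{w_2}\cdots b_{w_j}\pmod J,$$
where the product on the right is taken in $T$. Suppose that no two consecutive $w_i$ are linked. Then the word $w_1\cdots w_j$ is not in $J$. After applying $\pi^{\otimes j}$ and deleting the words of $J$, this word is the leading word. The corresponding elements of $A^Y_{j(n+1)}$ are therefore linearly independent.

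We count these sequences. By (5.3.1), $\Lambda'$ contains at most $|\Lambda'|^2/16$ ordered linked pairs. Discard the words that are linked to more than $|\Lambda'|/4$ words; there are at most $|\Lambda'|/4$ of them. Each remaining word can then be followed by at least $|\Lambda'|/2$ remaining words. Since
$$|\Lambda'|/2\ge\theta|\Lambda|/8\ge\theta c_nN^{n+1}/20\ge(\gamma'N)^{n+1},$$
we get $\dim A^Y_{j(n+1)}\ge(\gamma'N)^{j(n+1)}$. It remains to note that $\dim A^Y_{j(n+1)}\le(\dim A^Y_j)^{n+1}$. ∎

## 6. Multiple zeta values at the $N$-th roots of unity

**Theorem 6.1.** *Let $c_n$ and $\gamma$ be as in 1.3, so that $0.3936<\gamma<0.3945$.*

(i) *For every $\gamma''>\gamma$, there are $C$ and $N_0$ such that, for all $N\ge N_0$ and all $n$,*
$$D_n(N)\le d_n(N)\le C\,(\gamma''N)^n .$$

(ii) *For every positive $\gamma'<\gamma$, there are $\delta>0$ and $N_0$ such that, for all $N\ge N_0$ with $\varphi(N)\ge(1-\delta)N$ and all $n$,*
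$$d_n(N)\ge(\gamma'N)^n .$$

(iii) *If $N\to\infty$ with $\varphi(N)/N\to1$, then $d_n(N)/N^n\to c_n$ for each $n$. For $n=1,\dots,5$, these limits are*
$$\frac12,\quad\frac5{24},\quad\frac1{12},\quad\frac{19}{576},\quad\frac5{384}.$$

*Proof.* (i) The first inequality is 1.4 (a). Choose $\gamma_1\le1$ with $\gamma<\gamma_1<\gamma''$, and choose $n_0$ with $c_{n_0}<\gamma_1^{n_0}$. For $N$ large, $\dim A_{n_0}\le(\gamma_1N)^{n_0}$. Since $A$ is generated in degree one and $\dim A_i\le N^i$, we get
$$\dim A_n\le\gamma_1^{-n_0}(\gamma_1N)^n\qquad\text{for all }n .$$
Put $t=1/(\gamma''N)$. Then $a^Y(t)$ is at most $C_1:=\gamma_1^{-n_0}/(1-\gamma_1/\gamma'')$, while $Nt^2/(1-t)$ tends to $0$. By 1.5, $\sum d_n(N)t^n\le2C_1$ for $N$ large. Take $C=2C_1$.

(ii) By 1.4 (c), the codimension of $Y$ in $V$ is at most $(N-\varphi(N))/2+1$. By 1.5, $d_n(N)\ge\dim A^Y_n$. Now apply 5.1.

(iii) This is 1.5 together with 4.1. ∎

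**Corollary 6.2.** (i) *As $p$ tends to infinity through the primes,*
$$\frac1p\,\limsup_{n\to\infty}d_n(p)^{1/n}\longrightarrow\gamma ,$$
*and the same holds for the lower limit.*

(ii) *There is a constant $C$ such that, for all large $N$ and all $n$,*
$$D_n(N)\le d_n(N)\le C\Big(\frac{0.789\,N}{\varphi(N)}\Big)^nb_n(N).$$

*Proof.* Assertion (i) follows from 6.1 (i) and (ii). For (ii), take $\gamma''=0.3945$ in 6.1 (i), and use $b_n(N)\ge(\varphi(N)/2)^n$. ∎

**Remark 6.3.** The lower bounds concern $d_n$. To transfer them to $D_n$ one would need the period conjecture. We have not made the threshold $N_0$ explicit.

**Remark 6.4.** The series $c^\circ$ of 4.1 is what one would obtain if the approximately $N^2/24$ quadratic relations were, to first order in $N$, the only relations and had no syzygies. This is an analogue, in the level, of the conjecture of Broadhurst and Kreimer (1997). The series $c^\circ$ satisfies 3.1 and 3.2, and its growth rate $(3+\sqrt3)/12$ lies in the interval of 4.2. Our arguments do not show that $c_n=c^\circ_n$ for $n\ge6$, nor that $\gamma$ takes this value.

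## Appendix. Reminders on enveloping algebras and on ranks

Lie algebras are over $\mathbb Q$, graded in degrees $>0$, and finite dimensional in each degree.

**A.1.** We use the following standard facts. For free Lie algebras, see Reutenauer (1993).

(a) $U\mathfrak l$ has the same Hilbert series as $\mathrm{Sym}\,\mathfrak l$. This series is therefore multiplicative in extensions.

(b) A subalgebra of a free Lie algebra is free. If $\mathfrak l$ is free, then $U\mathfrak l$ is isomorphic to the tensor algebra on $\mathfrak l^{\rm ab}$, and every positively graded module $M$ has a minimal resolution
$$0\to U\mathfrak l\otimes H_1(\mathfrak l,M)\to U\mathfrak l\otimes H_0(\mathfrak l,M)\to M\to0 .$$

(c) The enveloping algebra of a free product $\mathfrak l*\mathfrak h$ is the direct sum of the alternating tensor products of the augmentation ideals of $U\mathfrak l$ and $U\mathfrak h$. If these two algebras have Hilbert series $P$ and $Q$, its Hilbert series is $1/(P^{-1}+Q^{-1}-1)$. For $\mathfrak l'\subset\mathfrak l$, the map $\mathfrak l'*\mathfrak h\to\mathfrak l*\mathfrak h$ is injective. Finally, by Lazard elimination,
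$$\mathrm{Lie}(E)*\mathfrak h=\mathrm{Lie}(U\mathfrak h\otimes E)\rtimes\mathfrak h .$$

**Lemma A.2.** *Let $L$ be a free Lie algebra and $T=UL$. Let $\mathfrak l$ act on $T$, compatibly with degrees, by operators of the form $w\mapsto\partial w+aw-wb$, where $a,b\in L$ and $\partial$ is a derivation of $L$. Let $\alpha:\mathfrak l\to L$ be the map $\ell\mapsto\ell(1)$. Then the orbit $U\mathfrak l(1)$ has dimension, in degree $n$, at least*
$$\dim(U\mathfrak l)_n-\sum_{j=1}^n\dim(\ker\alpha)_j\,\dim(U\mathfrak l)_{n-j}.$$

*Proof.* The operator $\ell$ raises the Poincaré–Birkhoff–Witt filtration of $T$ by at most one. On $\mathrm{gr}\,T=\mathrm{Sym}\,L$ it induces multiplication by $\alpha(\ell)$. So the associated graded of the orbit contains $\mathrm{Sym}(\alpha\mathfrak l)$, which is the quotient of $\mathrm{Sym}\,\mathfrak l$ by the ideal generated by $\ker\alpha$. ∎

**A.3.** Let $\Gamma$ be a finitely generated group, and let $S$ be a matrix over $\mathbb Z[\Gamma]$. Let $X_i$ be finite $\Gamma$-sets such that each $g\ne1$ fixes $o(|X_i|)$ points. Then the rank of $S$ acting on copies of $\mathbb Q[X_i]$, divided by $|X_i|$, tends to the von Neumann rank $\mathrm{rk}_\Gamma S$. This is the approximation theorem of Lück (1994), as extended by Farber (1998) and by Elek and Szabó (2005).

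If $\Gamma'$ has finite index in $\Gamma$, then $S$ may be viewed as a matrix over $\mathbb Z[\Gamma']$, and $\mathrm{rk}_{\Gamma'}S=[\Gamma:\Gamma']\,\mathrm{rk}_\Gamma S$.

Let $\Gamma'$ be the kernel of $\mathrm{GL}_n(\mathbb Z)\to\mathrm{GL}_n(\mathbb F_p)$, with $p$ an odd prime. Its index is $2|\mathrm{SL}_n(\mathbb F_p)|$. By Farkas and Linnell (2006), $\Gamma'$ satisfies the Atiyah conjecture: every matrix over $\mathbb Z[\Gamma']$ has an integral von Neumann rank.

**A.4.** All the $\ell^2$-Betti numbers of $\mathrm{SL}_4(\mathbb Z)$ vanish. See Borel (1985), and Gaboriau (2002) for the passage to non-uniform lattices. The trivial module of this group has a resolution by finitely generated free modules. By A.3, with $X_p=\mathbb F_p^4-\{0\}$, we get for each $i$
$$\dim H^i(\mathrm{SL}_4(\mathbb Z),\mathbb Q[X_p])=o(p^4).$$
By Shapiro's lemma, $H^i(\Gamma_1(4;p),\det)$ is a direct summand of this space. Its dimension is therefore also $o(p^4)$.
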